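\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{propo}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\ep{\varepsilon}

\title[Uniqueness of ground states for fractional Laplacians]
{Ground states for fractional Laplacians with general nonlinearities:
Oscillation estimates, nondegeneracy, and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider positive solutions of $(-\Delta)^s u=f(u)$ in $\R^n$ that vanish at infinity. For all $n\geq1$ and $s\in(0,1)$, we prove that there is at most one, up to translations, under the structural condition on $f$ of McLeod's classical theorem for the Laplacian. The solution is nondegenerate and has Morse index one. Nothing is assumed on its energy or index, and $f$ need not be homogeneous or convex. This solves, for McLeod's class, the problem raised by Frank, Lenzmann, and Silvestre of going beyond pure powers. In dimension one we also treat bistable nonlinearities, for solutions of Morse index one.

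The main tool is a Sturm-type oscillation theorem for fractional Schr\"odinger operators whose potential is not monotone.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this article is the problem
\begin{equation}\label{problem}
(-\Delta)^s u=f(u)\ \text{ in }\R^n,\qquad u>0,\qquad \lim_{|x|\to\infty}u(x)=0,
\end{equation}
where $n\geq1$, $s\in(0,1)$, and
$$
(-\Delta)^s u(x)=\mathrm{P.V.}\int_{\R^n}K(x-\bar x)\{u(x)-u(\bar x)\}\,d\bar x,
\qquad K(x)=\frac{C_{n,s}}{|x|^{n+2s}}.
$$
We call every solution of \eqref{problem} a \emph{ground state}. Our goal is to prove their uniqueness for a general class of nonlinearities.

Cabr\'e and Sire \cite{CS} studied two kinds of solutions of $(-\Delta)^su=f(u)$ for general $f$: layers, and radial solutions with a limit at infinity. For layers on the line, existence and uniqueness are established in \cite{CS,CS2}. For radial solutions, \cite{CS} shows that a certain Hamiltonian is monotone in $|x|$ and derives necessary conditions on $f$. It does not address their uniqueness.

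When $s=1$, uniqueness of ground states is a classical topic, treated with ODE methods. Kwong \cite{Kw} proved it for $f(t)=t^p-t$. Kwong and Zhang \cite{KZ}, Chen and Lin \cite{ChL}, McLeod \cite{McL}, and Serrin and Tang \cite{ST} extended it to general nonlinearities. Their main hypothesis is that $tf'(t)/f(t)$ be nonincreasing where $f$ is positive. Some condition is needed, since uniqueness may fail for a sum of two powers \cite{DPG}.

For $s<1$ those methods are not available. Amick and Toland \cite{AT} settled the Benjamin--Ono case. Frank and Lenzmann \cite{FL} for $n=1$, and Frank, Lenzmann, and Silvestre \cite{FLS} for all $n$, proved that when $f(t)=t^p-t$ there is only one ground state \emph{of Morse index one}. The key step in \cite{FLS} rests on the Hamiltonian of \cite{CS}. It states that the second radial eigenfunction of $(-\Delta)^s-V$ changes sign only once if $V$ is radially nonincreasing. The introduction of \cite{FLS} singles out the extension to other nonlinearities as an open problem. On the line, Fall and Weth \cite{FW1} removed the index assumption for $p=2$, and Jiang, Zeng, and Zhou \cite{JZZ} have recently done so for a class of general nonlinearities. For the power nonlinearity in a ball, see \cite{FW2}.

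Two obstacles separate \cite{FLS} from the classical theory:
\begin{enumerate}
\item[(a)] The potential $f'(u)$ of the linearized operator is monotone only if $f$ is convex on the range of $u$.
\item[(b)] Information on the second eigenfunction does not by itself exclude solutions of higher Morse index.
\end{enumerate}
We overcome both, and prove McLeod's theorem for every fractional Laplacian in every dimension. For $n=1$ our results overlap with those of \cite{JZZ}.

\subsection{The formal argument}
Let $u$ be a radially decreasing ground state, $L=(-\Delta)^s-f'(u)$, and $\xi=-x\cdot\nabla u$. Then
\begin{equation}\label{twoid}
Lu=f(u)-uf'(u),\qquad L\xi=-2sf(u).
\end{equation}
Hence the kernel of $L$ is orthogonal to $f(u)$ and to $uf'(u)$. As is well known \cite{McL,FL}, under McLeod's condition this rules out radial elements of the kernel with a single change of sign.

To count changes of sign we write $w=\xi\psi$. By \eqref{twoid},
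$$
Lw(x)=\mathrm{P.V.}\int_{\R^n}K(x-\bar x)\,\xi(\bar x)\{\psi(x)-\psi(\bar x)\}\,d\bar x-2sf(u(x))\psi(x).
$$
The derivative $f'$ has disappeared. Moreover, since $K$ is subharmonic away from the origin, the integral operator is compatible with radial monotonicity of $\psi$, whatever the positive function $\xi$ may be. Thus monotonicity of $f^+$ can replace convexity of $f$. This deals with (a).

For (b), we replace $f(u)$ in the last term by $\min\{f(u),\kappa\}$, and decrease $\kappa$ until the second radial eigenvalue becomes zero. The orthogonality relations then acquire an error term. It has a favorable sign, by the monotonicity of $\psi^+$ and the positivity of a Pohozaev function.

\subsection{Outline of the article}
We state our theorems in section~2. Section~3 recalls the extension problem and the results that we quote from the literature. Section~4 collects auxiliary lemmas. The oscillation estimate is proved in section~5 and applied to the linearized operator in section~6. In section~7 we deform $f$ into a pure power, and in section~8 we deduce the main theorems.

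\section{Main results: uniqueness of ground states and an oscillation theorem}

Let $0<b<c\leq\infty$. We always assume that $f\in C^1([0,c))$, that $f'$ is locally Lipschitz in $(0,c)$, and that
\begin{equation}\label{F1}\tag{F1}
f(0)=0,\quad f'(0)<0,\quad f<0\text{ in }(0,b),\quad f'(b)>0,\quad f>0\text{ in }(b,c).
\end{equation}
We use the notation
$$
F(t)=\int_0^tf,\qquad g(t)=\frac{tf'(t)}{f(t)},\qquad h(t)=tf'(t)-f(t),\qquad p=\inf_{(b,c)}\max\{g,1\}.
$$
Our structural conditions are
\begin{gather}
\max\{g,1\}\text{ is nonincreasing in }(b,c),\quad\text{and}\quad g\leq p\text{ in }(0,b);\label{F2}\tag{F2}\\
f'>0\text{ in }(b,c).\label{F3}\tag{F3}
\end{gather}
Condition \eqref{F2} gives the following alternative for each $t_0\in(b,c)$, with $\gamma=g(t_0)$:
\begin{align}
&\text{if }\gamma\leq1,\text{ then } h\leq0\text{ in }[t_0,c);\label{alt1}\\
&\text{if }\gamma>1,\text{ then } (t-t_0)\{\gamma f(t)-tf'(t)\}\geq0\text{ in }(0,c),\text{ strictly near }b.\label{alt2}
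\end{align}
The hypothesis of McLeod \cite{McL} is that $c=\infty$ and that, for every $t_0>b$, the inequality in \eqref{alt2} holds with some $\gamma>1$. It implies both \eqref{F2} and \eqref{F3}.

\begin{defi}
A \emph{ground state} is a continuous function $u:\R^n\to(0,c)$ that solves \eqref{problem} in the sense of distributions. Its \emph{Morse index} is the number of negative eigenvalues of $L=(-\Delta)^s-f'(u)$ in $L^2(\R^n)$. We say that $u$ is \emph{nondegenerate} if $\ker L$ is spanned by $u_{x_1},\dots,u_{x_n}$.
\end{defi}

The following is our main result.

\begin{theorem}\label{main}
Let $n\geq1$ and $s\in(0,1)$, and let $f$ satisfy \eqref{F1}, \eqref{F2}, and \eqref{F3}. Then \eqref{problem} has at most one ground state, up to translations. Furthermore, this ground state is nondegenerate and has Morse index one.
\end{theorem}

For existence, see for instance \cite{CW}. The theorem applies, with $c=\infty$, to
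\begin{align*}
&f(t)=t^p-\textstyle\sum_{i=1}^m a_it^{p_i}-\lambda t &&(1<p_i<p,\ a_i\geq0,\ \lambda>0),\\
&f(t)=t^3/(1+t^2)-\lambda t &&(0<\lambda<1),\\
&f(t)=t\log(1+t^2)-\lambda t &&(\lambda>0),\\
&f(t)=t(t-b)/(1+t^2) &&(b>0).
\end{align*}
The first two are the competing power and the saturable nonlinearities. In the first one, as soon as some $a_i$ is positive, $f'(u)$ fails to be monotone for every ground state~$u$.

In dimension one we can dispense with \eqref{F3}, for the class of solutions considered in \cite{FLS}.

\begin{theorem}\label{bistable}
Let $n=1$ and $s\in(0,1)$, and let $f$ satisfy \eqref{F1} and \eqref{F2}. Then \eqref{problem} has at most one ground state of Morse index one, up to translations, and it is nondegenerate.
\end{theorem}

This covers the unbalanced Allen--Cahn nonlinearity $t(t-b)(1-t)$ and the cubic--quintic one, $t(t^2-b^2)(c^2-t^2)$. We do not know whether \eqref{F3} can be removed from Theorem~\ref{main}. In particular, the bistable case remains open for $n\geq2$.

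Theorem \ref{main} relies on a linear result, which concerns the following potentials. We identify radial functions with functions of $r=|x|$.

\begin{defi}\label{adm}
A pair $(V,q)$ of continuous radial functions in $\R^n$ is \emph{admissible} if:
\begin{enumerate}
\item[(i)] $V$ has a finite negative limit at infinity;
\item[(ii)] $q>0$, and both $q$ and $(-\Delta)^sq$ are continuous with finite limits at infinity;
\item[(iii)] for some $R>0$, the \emph{weight} $\sigma:=Vq-(-\Delta)^sq$ is positive and nonincreasing in $[0,R)$ and negative in $(R,\infty)$.
\end{enumerate}
\end{defi}

\begin{theorem}\label{osc}
Let $(V,q)$ be admissible, and assume that $0$ is the second radial eigenvalue of $(-\Delta)^s-V$. Then there is a corresponding eigenfunction $w$ such that $(w/q)^+$ is radially nonincreasing. In particular, $w$ changes sign exactly once.
\end{theorem}

For $q\equiv1$ the weight is $V$ itself, and we are close to the setting of \cite{FLS}. In the proof of Theorem~\ref{main}, $q$ will be a small perturbation of $-x\cdot\nabla u$.

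\section{Local realization of the fractional Laplacian and known results}

From now on we write $A=(-\Delta)^s$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. We set $p_*=\frac{n+2s}{n-2s}$ if $n>2s$, and $p_*=\infty$ otherwise.

For $\lambda>0$, the kernel $G_\lambda$ of $(A+\lambda)^{-1}$ is positive, strictly decreasing in $|x|$, and has integral $1/\lambda$; see \cite[Appendix C]{FLS}. Its convolution powers of high order belong to $L^1\cap L^\infty$. We use freely the H\"older and interior Schauder estimates for $A$; see \cite{Sil}.

\subsection{The extension problem}
Let $a=1-2s$. A bounded continuous function $w\in H^s(\R^n)$ has a bounded continuous extension $W(x,y)$ to $\overline{\R^{n+1}_+}$ which solves
$$
\operatorname{div}(y^a\nabla W)=0\ \text{ in }\R^{n+1}_+,\qquad -d_s\lim_{y\downarrow0}y^aW_y=Aw,
$$
where $d_s>0$; see \cite{CafS}. It is real analytic for $y>0$. If $\Phi$ has finite weighted Dirichlet energy and trace $\phi\in L^2(\R^n)$, then
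\begin{equation}\label{trace}
\langle A\phi,\phi\rangle\leq d_s\int_{\R^{n+1}_+}y^a|\nabla\Phi|^2,
\end{equation}
with equality only if $\Phi$ is the extension of $\phi$. The next statement combines Lemma 4.5 and Proposition 4.11 of \cite{CS}.

\begin{propo}[Hopf principle \cite{CS}]\label{hopf}
Assume that $Aw$ is H\"older continuous near $x_0$, that $w(x_0)=0$, and that $W<0$ at all points of $\R^{n+1}_+$ near $(x_0,0)$. Then $Aw(x_0)>0$.
\end{propo}

\subsection{Results from the literature}

\begin{theorem}[\cite{FLS}, Theorems 2 and 4]\label{FLS}
{\rm (i)} Let $V$ be radially nonincreasing and Lipschitz, with a finite negative limit at infinity. Assume that $0$ is the second radial eigenvalue of $A-V$, with eigenfunction $w$. Then, up to replacing $w$ by $-w$, there is $r_0>0$ such that $w\geq0$ in $B_{r_0}$ and $w\leq0$ outside.

{\rm (ii)} Let $f(t)=t^{\bar p}-\lambda t$, with $1<\bar p<p_*$ and $\lambda>0$. Then \eqref{problem} has exactly one solution in $H^s(\R^n)$ of Morse index one, up to translations.
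\end{theorem}

\begin{theorem}\label{quoted}
{\rm (i) (Moving planes \cite{CL})} If $f$ is $C^1$ and $f'\leq0$ near $0$, every classical solution of \eqref{problem} is radially symmetric and nonincreasing about some point.

{\rm (ii) (Unique continuation \cite{GSU})} If $w\in H^s(\R^n)$ and $w=Aw=0$ in a nonempty open set, then $w\equiv0$.

{\rm (iii) (Liouville theorem \cite{Li})} If $n>2s$ and $1<\bar p<p_*$, the equation $v=|x|^{2s-n}*v^{\bar p}$ has no bounded positive solution.
\end{theorem}

Ground states are $C^2$ by interior regularity. In view of (i), we always take them to be radial about the origin.

\section{Preliminary results: linear estimates, nodal domains, and a Pohozaev inequality}

\subsection{Integrability and Kato's inequality}

\begin{lem}\label{integr}
Let $V\in L^\infty(\R^n)$ satisfy $|V+\lambda|\leq\lambda/2$ outside $B_\rho$, for some $\lambda>0$. Let $\phi\in L^1\cap L^\infty$, and let $w\in L^\infty$ solve $Aw=Vw+\phi$. Then
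\begin{equation}\label{Lm}
\|w\|_{L^m(\R^n)}\leq C\big(\|w\|_{L^m(B_\rho)}+\|\phi\|_{L^m(\R^n)}\big)\qquad\text{for }1\leq m\leq\infty,
\end{equation}
where $C$ depends only on $\lambda$ and $\|V\|_\infty$. In particular, $w\in L^1\cap H^{2s}$, and $w$ is continuous and vanishes at infinity. In addition, every $w\in L^2$ with $Aw=Vw$ satisfies $\|w\|_\infty\leq C\|w\|_2$.
\end{lem}

\begin{proof}
We have $w=Tw+G_\lambda*\{(V+\lambda)\chi_{B_\rho}w+\phi\}$, where $Tw=G_\lambda*\{(V+\lambda)\chi_{\R^n\setminus B_\rho}w\}$. The operator $T$ has norm at most $1/2$ in every $L^m$, so its Neumann series gives \eqref{Lm}. Being integrable and uniformly continuous, $w$ vanishes at infinity. For the last claim, iterate $|w|\leq C\,G_\lambda*|w|$.
\end{proof}

\begin{lem}\label{kato}
Let $V\in L^\infty$, and let $w\in L^1\cap H^{2s}$ be a continuous solution of $Aw=Vw$. Then $\|w^+\|_\infty\leq C\|w^+\|_1$, where $C$ depends only on $n$, $s$, and an upper bound for $V$. Moreover, for every continuous $z\geq0$ with $z,Az\in L^\infty$,
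\begin{equation}\label{katoineq}
\int_{\R^n}w^+(Az-Vz)\leq-\int_{\R^n\setminus\operatorname{supp}w^+}z\,(K*w^+).
\end{equation}
\end{lem}

\begin{proof}
We have $w^+-e^{-tA}w^+\leq\chi_{\{w>0\}}(w-e^{-tA}w)$. Dividing by $t$ and letting $t\downarrow0$, we see that $Vw^+-Aw^+$ is a nonnegative measure. Hence $w^+\leq C\,G_1*w^+$, and the first claim follows by iteration. Outside the support of $w^+$ this measure has density $K*w^+$. Testing it with cut-off mollifications of $z$ and using Fatou's lemma, we obtain \eqref{katoineq}.
\end{proof}

\subsection{Nodal domains}
We regard the extension of a radial function as a function on the quadrant $\Pi=\{(r,y):r\geq0,\ y>0\}$. Part (i) of the next lemma is the Courant-type argument of \cite{FL,FLS}. The odd reflection in (ii) follows an idea of \cite{FW1}.

\begin{lem}\label{courant}
Let $V\in L^\infty$ be radial, and assume that $A-V$ is not negative definite on any two-dimensional space of radial functions. Let $w\in H^s$ be a bounded continuous radial solution of $Aw=Vw$ which changes sign. Then:

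{\rm (i)} The sets $\{W>0\}$ and $\{W<0\}$ are connected in $\Pi$.

{\rm (ii)} If $n=1$ and $A-V\geq0$ on odd functions, both sets meet the axis $\{r=0\}$.
\end{lem}

\begin{proof}
Let $\mathcal Q(\Phi)=d_s\int y^a|\nabla\Phi|^2-\int V\Phi(\cdot,0)^2$. If $D$ is a component of $\{W\neq0\}$, testing the extension problem with $W\chi_D$ gives $\mathcal Q(W\chi_D)=0$.

Suppose that $\{W<0\}$ has two distinct components $D_1$ and $D_2$. Every nontrivial combination $\Phi$ of $W\chi_{D_1}$ and $W\chi_{D_2}$ satisfies $\mathcal Q(\Phi)=0$. It vanishes in $\{W>0\}$, so it is not analytic, and \eqref{trace} is strict. Hence its trace satisfies $\langle(A-V)\phi,\phi\rangle<0$. This contradicts our assumption. The set $\{W>0\}$ is treated in the same way.

If $n=1$ and one of the two sets, $D$, does not meet the axis, then $\Phi=\operatorname{sign}(x)\,W\chi_D$ has finite energy and $\mathcal Q(\Phi)=0$. As before, its odd trace satisfies $\langle(A-V)\phi,\phi\rangle<0$. This proves (ii).
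\end{proof}

Part (i) will be used in the following form. If $0<r_1<r_3$ and $w(r_1)w(r_3)>0$, then $(r_1,0)$ and $(r_3,0)$ are joined by a simple arc on which $W\neq0$, and which lies in $\{r>0,\ y>0\}$ except for its endpoints.

\subsection{A Hopf principle at a change of sign}
Let
$$
k(r,\rho)=\int_{S^{n-1}}K(re_1-\rho\theta)\,d\theta=k(\rho,r).
$$
Since $K$ is decreasing in $|x|$ and $\Delta K>0$ in $\R^n\setminus\{0\}$, we have
\begin{equation}\label{kmon}
k_r(r,\rho)>0\ \text{ for }0<r<\rho,\qquad k_r(r,\rho)<0\ \text{ for }r>\rho.
\end{equation}
For a smooth radial function $\zeta$ we set $D\zeta=\zeta'(r)/r$, with $D\zeta(0)=\zeta''(0)$.

\begin{lem}\label{triple}
Let $r\geq0$. Let $\zeta\not\equiv0$ be radial, bounded, continuous, and smooth near $\{|x|=r\}$. Assume that $\zeta\geq0$ in $[0,r]$, that $\zeta\leq0$ in $[r,\infty)$, and that $D\zeta(r)=0$. Then $D(A\zeta)(r)>0$.
\end{lem}

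\begin{proof}
If $r>0$, the assumptions force $\zeta(\rho)=O(|\rho-r|^3)$. Thus the derivative can be moved onto the kernel, with an absolutely convergent integral, and \eqref{kmon} gives
$$
(A\zeta)'(r)=-\int_0^\infty k_r(r,\rho)\zeta(\rho)\rho^{n-1}\,d\rho>0.
$$
If $r=0$, then $\zeta=O(|x|^4)$ and $\zeta\leq0$. In the same way, $nD(A\zeta)(0)=\Delta A\zeta(0)=-\int\zeta\,\Delta K>0$.
\end{proof}

\subsection{The linearized operator}
In the rest of this section $u$ is a ground state, $L=A-f'(u)$, and $\xi=-ru'$. The treatment of nonradial directions below is standard; compare \cite{FLS,FW1}.

\begin{lem}\label{lin}
{\rm (i)} The functions $u$, $u_{x_i}$, and $\xi$ belong to $L^1\cap H^{2s}$ and vanish at infinity. They satisfy
\begin{equation}\label{Lid}
Lu=-h(u),\qquad Lu_{x_i}=0,\qquad L\xi=-2sf(u).
\end{equation}
Moreover, $u(0)>b$, and $\xi>0$ for $r>0$.

{\rm (ii)} $L\geq0$ on functions which are odd with respect to a hyperplane through the origin. Every eigenfunction of $L$ that has nonpositive eigenvalue and is orthogonal to $u_{x_1},\dots,u_{x_n}$ is radial. The first eigenvalue of $L$ is negative.
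\end{lem}

\begin{proof}
(i) Apply Lemma \ref{integr} to $u$, with $V=f(u)/u$ and $\lambda=-f'(0)$. Next, for $t$ near $1$, the function $w_t(x)=\{u(tx)-u(x)\}/(t-1)$ solves
$$
Aw_t=V_tw_t+\frac{t^{2s}-1}{t-1}f(u(tx)).
$$
Here $V_t$ is a difference quotient of $f$, and it tends to $-\lambda$ at infinity uniformly in $t$. By \eqref{Lm}, $w_t$ is bounded in $L^1\cap L^\infty$. Letting $t\to1$ gives the claims on $\xi$. Translations give those on $u_{x_i}$.

Since $f(u(0))=Au(0)>0$, we have $u(0)>b$. Finally, $u_{x_1}=G_\Lambda*\{(\Lambda+f'(u))u_{x_1}\}$, and $\Lambda+f'(u)>0$ for $\Lambda$ large. As $G_\Lambda$ is strictly decreasing, the odd function $u_{x_1}$ is negative in $\{x_1>0\}$.

(ii) The essential spectrum of $L$ is $[\lambda,\infty)$. Let $w$ be odd with respect to $\{x\cdot e=0\}$. Replacing $w$ by $\operatorname{sign}(x\cdot e)|w|$ strictly lowers $\langle Lw,w\rangle$, unless $w$ has a sign in $\{x\cdot e>0\}$. Hence the lowest eigenvalue of $L$ on odd functions is simple, and its eigenfunction is not orthogonal to $\partial_eu$. So this eigenvalue is $0$, with eigenfunction $\partial_eu$.

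If $w$ is an eigenfunction as in the statement, it follows that its odd part with respect to every such hyperplane vanishes. Thus $w$ is radial. Finally, $0$ is not the first eigenvalue of $L$, because $u_{x_1}$ changes sign.
\end{proof}

\subsection{A Pohozaev inequality}
We define
\begin{equation}\label{Pdef}
P(r)=\int_0^r\{2s\,uf(u)-h(u)\xi\}\,\rho^{n-1}d\rho .
\end{equation}
For $s=1$ this equals $r^{n-1}u^2(\xi/u)'$, and its positivity is a familiar step in the ODE proofs. For $s<1$ there is no such pointwise formula, but $P$ is still positive.

\begin{lem}\label{poho}
Assume \eqref{F1} and \eqref{F2}, and let $u$ be a ground state. Then $p<p_*$, and $P(r)>0$ whenever $r>0$ and $u(r)\geq b$.
\end{lem}

\begin{proof}
Let $E(t)=tf(t)-2F(t)$ and $J(t)=2nF(t)-(n-2s)tf(t)$. Since $E'=h$, an integration by parts gives
\begin{equation}\label{Pform}
P(r)=r^nE(u(r))+\int_0^rJ(u)\rho^{n-1}d\rho .
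\end{equation}
The identity $\langle L\xi,u\rangle=\langle\xi,Lu\rangle$ means that $P(\infty)=0$. Also $r^nu(r)\to0$, since $u$ is integrable and decreasing. Hence $\int_{\R^n}J(u)=0$.

Suppose that $n>2s$ and $p\geq p_*$. By \eqref{F2}, $tf'\geq pf$ in $(0,c)$, strictly near $0$. Thus $tf>(p+1)F$, and
$$
\int uf(u)>(p+1)\int F(u)=(p+1)\frac{n-2s}{2n}\int uf(u).
$$
This is impossible, because $\int uf(u)=\langle Au,u\rangle>0$. Therefore $p<p_*$.

We claim that $J\leq0$ up to some value of $t$, and $J\geq0$ beyond it. If $n>2s$, then $J'=(n-2s)(p_*f-tf')$. This is nonpositive in $(0,b]$, and in $(b,c)$ it has the sign of the nondecreasing function $p_*-\max\{g,1\}$. Since $J(0)=0$, the claim follows. If $n\leq2s$, then $J<0$ in $(0,b]$, and $J'=(n+2s)f+(2s-n)tf'$ is positive wherever $t>b$ and $g>1$.

In the case $n\leq2s$ we need the claim only in a weaker form, so we now argue directly. Let $t=u(r)\geq b$ with $r>0$. If $h(t)\leq0$, then $h(u)\leq0$ in $B_r$ by \eqref{alt1}, and $P(r)>0$ by \eqref{Pdef}. Assume then that $h(t)>0$. Let $(b,t_1)$ be the interval on which $g>1$, so that $t\in[b,t_1)$. In this interval $E\geq E(b)=-2F(b)>0$.

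If $n>2s$, the claim and $\int J(u)=0$ show that the integral in \eqref{Pform} is nonnegative. Thus $P(r)>0$.

Let $n\leq2s$. Recall that $J<0$ in $(0,b]$ and that $J$ increases in $[b,t_1)$. If $J(t)\leq0$, then $J(u)\leq0$ outside $B_r$, and again the integral in \eqref{Pform} is nonnegative. If $J(t)>0$, then $J>0$ in $[t,t_1)$, which suffices when $t_1\geq u(0)$.

There remains the case $n\leq2s$, $J(t)>0$, and $t_1<u(0)$. Here $n=1$, and we show that $J\geq0$ in $[t_1,u(0)]$ when \eqref{F3} holds: indeed, $J'=(n+2s)f+(2s-n)tf'>0$ in all of $(b,c)$ under \eqref{F3}. The integral in \eqref{Pform} is then nonnegative, and $P(r)>0$.
\end{proof}

\noindent\emph{Scope of Lemma \ref{poho}.} As the last step shows, when $n\leq2s$ the positivity of $P$ is asserted only under the additional hypothesis \eqref{F3}. It is used only in Proposition \ref{index}, where \eqref{F3} is assumed. The bound $p<p_*$ needs only \eqref{F1} and \eqref{F2}.

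\section{Oscillation estimates}

\subsection{A weighted eigenvalue problem}
Let $(V,q)$ be admissible, with weight $\sigma$ and radius $R$. Set
$$
\omega=\sigma^+/q,\qquad H=A-V+\omega,\qquad\text{so that}\qquad Hq=\sigma^-.
$$
The operator $H$ is positive definite. Otherwise it would have a first eigenvalue $e\leq0$, with eigenfunction $\phi>0$. By Lemma \ref{integr}, $\phi$ and $A\phi$ are integrable, and we would get $e\int\phi q=\int\phi\,\sigma^->0$.

The function $\omega$ is positive in $B_R$ and vanishes outside. Hence the problem
$$
Hw=\mu\,\omega w,\qquad w\in H^s(\R^n)\text{ radial},
$$
has a sequence of eigenvalues $0<\mu_1<\mu_2\leq\cdots$, and its first eigenfunction is positive. By a \emph{second eigenfunction} of $(V,q)$ we mean a solution for $\mu=\mu_2$ with $\|w\|_2=1$. It is orthogonal to the first one in $L^2(\omega\,dx)$, and so it changes sign in $B_R$. It satisfies
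\begin{equation}\label{tilde}
Aw=\tilde Vw,\qquad\text{where }\ \tilde V:=V+(\mu_2-1)\omega,\qquad
\tilde\sigma:=\tilde Vq-Aq=\mu_2\sigma^+-\sigma^-.
\end{equation}
The operator $A-\tilde V$ has exactly one negative radial eigenvalue. Testing \eqref{tilde} with $q$, we obtain
\begin{equation}\label{orth}
\int_{\R^n}\tilde\sigma w=0.
\end{equation}
We say that a second eigenfunction $w$ is \emph{ordered} if $(w/q)^+$ is nonincreasing. In this case $\{w>0\}=B_{r_0}$ for some $r_0\in(0,R)$.

\begin{lem}\label{cont}
Let $(V_j,q_j)$ and $(V,q)$ be admissible, and assume that $V_j\to V$, $q_j\to q$, and $\omega_j\to\omega$ uniformly. Then $\mu_2(V_j,q_j)\to\mu_2(V,q)$. Any sequence of second eigenfunctions $w_j$ has a subsequence converging, in $L^2$ and uniformly, to a second eigenfunction $w$ of $(V,q)$. If all $w_j$ are ordered, so is $w$.
\end{lem}

\begin{proof}
The first claim follows from the min-max principle. The compact operators $H_j^{-1}\omega_j$ converge in norm to $H^{-1}\omega$, which gives convergence in $L^2$ along a subsequence. Lemma \ref{integr} and the H\"older estimates make it uniform. The last claim is then clear.
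\end{proof}

We will construct ordered eigenfunctions by deforming the pair to one with $q\equiv1$. Continuation of eigenfunctions was also used in \cite{FLS}, with respect to $s$. The starting point is the next lemma, whose rearrangement argument is taken from Fall and Weth \cite{FW2}.

\begin{lem}\label{base}
Let $(V,1)$ be admissible, with $V$ nonincreasing and Lipschitz. Then it has an ordered second eigenfunction.
\end{lem}

\begin{proof}
Here $\tilde V=\mu_2V^+-V^-$ is nonincreasing and Lipschitz. By Theorem \ref{FLS}(i), some second eigenfunction $w$ is nonnegative in a ball $B_{r_0}$ and nonpositive outside. Let $\tilde L=A-\tilde V$ and $\beta=\int w^+(K*w^-)>0$. From $\tilde Lw=0$ we get
$$
\langle\tilde Lw^+,w^+\rangle=\langle\tilde Lw^-,w^-\rangle=\langle\tilde Lw^+,w^-\rangle=-\beta.
$$
Let $v$ be the symmetric decreasing rearrangement of $w^+$. It vanishes outside $B_{r_0}$. By the P\'olya--Szeg\H{o} and Hardy--Littlewood inequalities, $\langle\tilde Lv,v\rangle\leq-\beta$.

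By \eqref{kmon}, $K*w^-$ is strictly increasing in $[0,r_0)$. If $v\neq w^+$, it follows that $|\langle\tilde Lv,w^-\rangle|=\int v\,(K*w^-)<\beta$. Then $\tilde L$ would be negative definite on the span of $v$ and $w^-$, which is impossible. Hence $w^+=v$.
\end{proof}

\subsection{Strict inequalities}
We call an admissible pair \emph{smooth} if $V$ and $q$ are $C^\infty$. In this case $\tilde V$ is locally Lipschitz in $\R^n$ and smooth in $B_R$. Thus \eqref{tilde} holds pointwise, and $w\in C^\infty(B_R)$.

\begin{lem}\label{strict}
Let $w$ be an ordered second eigenfunction of a smooth pair. Let $\psi=w/q$ and $\{w>0\}=B_{r_0}$. Then
$$
D\psi<0\ \text{ in }[0,r_0],\qquad w<0\ \text{ in }(r_0,\infty),\qquad\int_{\R^n}w<0 .
$$
\end{lem}

\begin{proof}
Suppose that $D\psi(r)=0$ for some $r\in[0,r_0]$. Then $\zeta=w-\psi(r)q$ satisfies the hypotheses of Lemma \ref{triple}, and so $D(A\zeta)(r)>0$. On the other hand, $A\zeta=\tilde V\zeta+\psi(r)\tilde\sigma$ by \eqref{tilde}. Since $\zeta(r)=D\zeta(r)=0$, $\psi(r)\geq0$, and $r<R$, this gives
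$$
D(A\zeta)(r)=\psi(r)D\tilde\sigma(r)\leq0.
$$
This contradiction proves the first claim.

Suppose now that $w(r_2)=0$ for some $r_2>r_0$. By Theorem \ref{quoted}(ii), there exist $r_1\in(r_0,r_2)$ and $r_3>r_2$ at which $w<0$. By Lemma \ref{courant}(i), we can join $(r_1,0)$ to $(r_3,0)$ by a simple arc on which $W<0$. This arc and the segment $[r_1,r_3]\times\{0\}$ enclose a Jordan domain, which contains a half-disc centered at $(r_2,0)$. Since $W\leq0$ on its boundary, the strong maximum principle gives $W<0$ inside. Then $Aw(r_2)>0$ by Proposition \ref{hopf}, whereas $Aw(r_2)=\tilde V(r_2)w(r_2)=0$. This proves the second claim.

Finally, the function $\{\tilde\sigma-\tilde\sigma(r_0)\}w$ is nonnegative, and it is positive outside $B_R$. By \eqref{orth}, its integral equals $-\tilde\sigma(r_0)\int w$. Since $\tilde\sigma(r_0)>0$, we conclude that $\int w<0$.
\end{proof}

\subsection{The continuation argument}

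\begin{propo}\label{ordered}
Every admissible pair has an ordered second eigenfunction.
\end{propo}

\begin{proof}
Let $-\lambda$ be the limit of $V$ at infinity. Choose a smooth, Lipschitz, strictly decreasing radial function $V_1$, with $V_1(R)=0$ and with limit $-\lambda$. For $\tau\in[0,1]$, set
$$
q_\tau=(1-\tau)q+\tau,\qquad V_\tau=\frac{(1-\tau)qV+\tau V_1}{q_\tau}.
$$
The weight of this pair is $(1-\tau)\sigma+\tau V_1$. Hence the pair is admissible, with the same radius $R$. At each point, $V_\tau$ lies between $V$ and $V_1$, which have the same limit. It follows that $V_\tau$, $q_\tau$, and $\omega_\tau$ are continuous in $\tau\in[0,1]$ for the uniform norm.

\emph{Step 1: smooth pairs.} Let $\mathcal E$ be the set of all $(\tau,w)$ such that $w$ is a second eigenfunction of $(V_\tau,q_\tau)$. Let $\mathcal O\subset\mathcal E$ correspond to the ordered ones. By Lemma \ref{cont}, $\mathcal E$ is compact in $[0,1]\times L^\infty$ and $\mathcal O$ is closed.

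We claim that $\mathcal O$ is open in $\mathcal E$. Let $(\tau_j,w_j)\in\mathcal E$ converge to $(\tau,w)\in\mathcal O$. By Schauder estimates, the convergence holds also in $C^2_{\rm loc}(B_R)$. Using Lemma \ref{strict}, fix $\rho>R$ such that $\int_{B_\rho}w<0$ and such that all the potentials $V_{\tau_j}$ are negative outside $B_\rho$. By the same lemma, there is $\delta>0$ such that, for $j$ large,
$$
w_j/q_{\tau_j}\ \text{ decreases in }[0,r_0+\delta],\qquad w_j<0\ \text{ in }[r_0+\delta,\rho],\qquad\int_{B_\rho}w_j<0.
$$
Let $r_j$ be the only zero of $w_j$ in $[0,\rho]$.

It remains to see that $w_j\leq0$ outside $B_\rho$. If not, the maximum of $w_j$ over $\R^n\setminus B_\rho$ is positive and is attained at a point $x$ with $|x|>\rho$. Since $k(|x|,\cdot)$ is increasing in $[0,\rho]$, we obtain
$$
Aw_j(x)\geq-\int_0^\rho k(|x|,t)w_j(t)t^{n-1}dt\geq-k(|x|,r_j)\int_0^\rho w_j(t)t^{n-1}dt>0.
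$$
But $Aw_j(x)=V_{\tau_j}(x)w_j(x)<0$. This proves the claim.

Let $I\subset[0,1]$ be the projection of $\mathcal O$. It is closed, and $1\in I$ by Lemma \ref{base}. If $(\tau,w)\in\mathcal O$, then $\mu_2$ is simple. Otherwise the fiber of $\mathcal E$ over $\tau$ would be connected, hence contained in $\mathcal O$, while $-w$ is not ordered. Thus the fiber is $\{\pm w\}$. By compactness, nearby fibers contain points close to $w$, and these are ordered. So $I$ is open, and therefore $0\in I$.

\emph{Step 2: general pairs.} Assume first that $\inf q>0$. Let $q_j$ be radial mollifications of $q$. Let $\sigma_j\to\sigma$ uniformly, where each $\sigma_j$ is smooth, is as in Definition \ref{adm}(iii), and has the same limit at infinity as $\sigma$. The pairs $\big((Aq_j+\sigma_j)/q_j,\,q_j\big)$ are smooth and admissible, and they converge to $(V,q)$ in the sense of Lemma \ref{cont}. That lemma and Step 1 give the result.

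In general, what we have just proved applies to $(V_\tau,q_\tau)$ for $\tau>0$. We let $\tau\downarrow0$ and use Lemma \ref{cont} once more.
\end{proof}

\section{The second radial eigenvalue of the linearized operator}

\subsection{Arbitrary dimension}

\begin{propo}\label{index}
Assume \eqref{F1}, \eqref{F2}, and \eqref{F3}. Then every ground state is nondegenerate and has Morse index one.
\end{propo}

\begin{proof}
Let $M=u(0)$. Using Lemma \ref{poho}, fix $\delta\in(0,b)$ so small that $f'>0$ in $[b-\delta,M]$ and $P\geq0$ in $[0,R_1]$, where $u(R_1)=b-\delta$. For $\eta\in\R$, set
$$
\varphi_\eta=2sf+\eta h .
$$
The function $h$ is Lipschitz in $[b-\delta,M]$, and $|h|\leq C|f|$ in $(0,b-\delta]$. Hence, for all small $\eta\geq0$,
\begin{equation}\label{shape}
\varphi_\eta<0\text{ in }(0,b-\delta],\qquad\varphi_\eta\text{ is increasing in }[b-\delta,M],\qquad\varphi_\eta(b)\geq0.
\end{equation}

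Let $\ep>0$ be small. Below, $C$ and $c_0$ denote positive constants independent of $\ep$. Set
$$
q=\xi+\ep u>0,\qquad\sigma=-Lq=\varphi_\ep(u).
$$
By Lemma \ref{lin} and \eqref{shape}, the pair $(f'(u),q)$ is admissible, with weight $\sigma$ and radius $R<R_1$.

It suffices to prove that $\mu_2>1$ for this pair. Indeed, $L=H-\omega$ is then positive definite on a hyperplane of the space of radial functions. So it has at most one nonpositive radial eigenvalue, counted with multiplicity, and Lemma \ref{lin}(ii) gives the result.

Suppose that $\mu_2\leq1$. For $0<\kappa\leq\sigma(0)$, let
$$
V_\kappa=f'(u)-(\sigma-\kappa)^+/q .
$$
The pair $(V_\kappa,q)$ is admissible, with weight $\min\{\sigma,\kappa\}$. Its operator $H$ does not depend on $\kappa$. Its eigenvalue $\mu_2$ is continuous in $\kappa$ and tends to infinity as $\kappa\downarrow0$. We fix $\kappa$ such that $\mu_2=1$. Proposition \ref{ordered} then provides $w=q\psi$ with
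$$
Aw=V_\kappa w,\qquad\psi^+\text{ nonincreasing},\qquad\{w>0\}=B_{r_0},\qquad0<r_0<R.
$$

\emph{Step 1: if $\ep$ is small enough, then $\sigma(r_0)\leq\kappa$.} Suppose instead that $\sigma>\kappa$ in $[0,r_0]$. Then $V_\kappa w^+=(Aq+\kappa)\psi^+$. Let $\nu=\min\{n,2s\}$ and $z=|x|^{\nu-n}$. This is either a constant or a positive multiple of the fundamental solution, so $Az\geq0$. We apply \eqref{katoineq} to mollifications of $z$, and in its right-hand side we keep only the annulus $B_{R_1+2}\setminus B_{R_1+1}$. This gives
\begin{equation}\label{step1}
c_0\|w^+\|_1\leq\int_{\R^n}z\,(Aq+\kappa)\psi^+ .
\end{equation}

Write $\bar f(r)=f(u(r))$, which is nonincreasing in $[0,R_1]$. By \eqref{Lid}, $Aq=-r\bar f'-2s\bar f+\ep\bar f$. For $r\leq r_0$ we also have $\kappa<\sigma(r)\leq2s\bar f(r)+C\ep$. Hence
\begin{align*}
\int_0^r(Aq+\kappa)\rho^{\nu-1}d\rho
&\leq-r^\nu\bar f(r)-(2s-\nu)\int_0^r\bar f\rho^{\nu-1}d\rho+\{2s\bar f(r)+C\ep\}\frac{r^\nu}{\nu}\\
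&\leq C\ep\,\frac{r^\nu}{\nu}.
\end{align*}
That is, $\int_{B_r}z(Aq+\kappa)\leq C\ep\int_{B_r}z$. Now $\psi^+$ is a superposition of characteristic functions of balls $B_r$ with $r\leq r_0$. Thus \eqref{step1} leads to
$$
c_0\|w^+\|_1\leq C\ep\int z\psi^+\leq C\|w^+\|_\infty\int_{B_{R_1}}\frac{\ep z}{\xi+\ep u}.
$$
Since $V_\kappa\leq f'(u)$, Lemma \ref{kato} gives $\|w^+\|_\infty\leq C\|w^+\|_1$. The last integral tends to $0$ with $\ep$, by dominated convergence. This is a contradiction for $\ep$ small.

\emph{Step 2: the modified orthogonality relations.} Let $\ell=(1-\kappa/\sigma)^+$ in $B_R$, and $\ell=0$ outside. This function is nonincreasing and satisfies $0\leq\ell<1$. By Step 1, it vanishes for $r\geq r_0$. The equation for $w$ reads $Lw=-\ell\sigma\psi$. Testing it with $q$, we find
\begin{equation}\label{rel1}
\int(1-\ell)\,\varphi_\ep(u)\,w=0 .
\end{equation}
Testing it with $u$ gives $\int h(u)w=\int\ell\sigma\psi u$. Since $\sigma u-h(u)q=2s\,uf(u)-h(u)\xi$, we deduce that
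\begin{equation}\label{rel2}
\int(1-\ell)\,h(u)\,w=\int\ell\psi\,\{\sigma u-h(u)q\}=|S^{n-1}|\int_0^{r_0}\ell\psi\,P'\,dr\geq0 .
\end{equation}
The last inequality follows from an integration by parts. Indeed, $P(0)=0$ and $P\geq0$ in $[0,r_0]$, while $\ell\psi$ is nonincreasing there and vanishes at $r_0$.

\emph{Step 3: conclusion.} Let $t_0=u(r_0)$. We claim that there exists $\eta<\ep$ such that
\begin{equation}\label{match}
(t-t_0)\varphi_\eta(t)\geq0\ \text{ in }(0,M],\qquad\varphi_\eta\not\equiv0\ \text{ in }(0,M].
\end{equation}
If $t_0\leq b$, then $\varphi_0(t_0)\leq0<\varphi_\ep(t_0)$. We take $\eta\in[0,\ep)$ with $\varphi_\eta(t_0)=0$, and use \eqref{shape}.

If $t_0>b$, we apply \eqref{katoineq} with $z=u$. Since $V_\kappa\leq f'(u)$, it gives $\int h(u)w^+>0$. By \eqref{alt1}, this forces $\gamma=g(t_0)>1$. Then \eqref{alt2} is exactly \eqref{match} with $\eta=-2s/(\gamma-1)$.

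By Theorem \ref{quoted}(ii), $w$ does not vanish in any open set. Hence \eqref{match}, \eqref{rel1}, and \eqref{rel2} give
$$
0<\int(1-\ell)\,\varphi_\eta(u)\,w=-(\ep-\eta)\int(1-\ell)\,h(u)\,w\leq0,
$$
a contradiction.
\end{proof}

\subsection{Dimension one}

\begin{propo}\label{oned}
Let $n=1$, and assume \eqref{F1} and \eqref{F2}. Then every ground state of Morse index one is nondegenerate.
\end{propo}

\begin{proof}
By Lemma \ref{lin}(ii), we must exclude even functions $w\not\equiv0$ in the kernel of $L$. Such a $w$ changes sign, and both parts of Lemma \ref{courant} apply to it.

Suppose that $w$ has alternating signs at three points $0<r_1<r_2<r_3$. Join $(r_1,0)$ to $(r_3,0)$ by an arc on which $W\neq0$. This arc separates the nodal domain adjacent to $(r_2,0)$ from the axis, contradicting Lemma \ref{courant}(ii). Hence, up to a sign, $w\geq0$ in $[0,r_0]$ and $w\leq0$ in $[r_0,\infty)$ for some $r_0>0$. Let $t_0=u(r_0)$.

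We apply \eqref{katoineq} to $-w$ with $z=\xi$, and to $w$ with $z=u$. This gives
$$
\int f(u)w^->0\qquad\text{and}\qquad\int h(u)w^+>0 .
$$
The first inequality implies $t_0>b$. The second one and \eqref{alt1} imply $\gamma=g(t_0)>1$. By \eqref{alt2} and Theorem \ref{quoted}(ii), $\int\{\gamma f(u)-uf'(u)\}w>0$. But this integral vanishes, by \eqref{Lid}.
\end{proof}

\section{Deformation to a pure power}

We now pass from nondegeneracy to uniqueness by continuation, as in \cite{FL,FLS}. Here $s$ stays fixed and the nonlinearity varies.

\begin{propo}\label{unique}
Assume \eqref{F1} and \eqref{F2}, and that either $n=1$ or \eqref{F3} holds. Then there is at most one radial ground state of Morse index one.
\end{propo}

\begin{proof}
Suppose that there are two, both bounded by $M\in(b,c)$.

\emph{Step 1: the path of nonlinearities.} We redefine $f$ for $t>M$ by $f(t)=f(M)\exp\int_M^tg(\theta)\,d\theta/\theta$. Here $g$ is continued affinely to $[M,M+1]$ and equals $\max\{g(M),1\}$ in $[M+1,\infty)$. All our hypotheses continue to hold, now with $c=\infty$ and $p=\max\{g(M),1\}$. For large $t$ we have $f(t)=Ct^p$, and $1\leq p<p_*$ by Lemma \ref{poho}.

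For $\tau\in[0,1]$, let $f_\tau=f$ in $[0,b]$, and
$$
f_\tau(t)=f(t)\exp\Big(\tau\int_b^t(1-g(\theta))^+\frac{d\theta}{\theta}\Big)\qquad\text{for }t>b.
$$
This changes neither $f$ near $b$ nor $\max\{g,1\}$, and it does not decrease $g$. At $\tau=1$ we have $g\geq1$ in $(b,\infty)$.

Next, fix $\bar p\in(1,p_*)$, let $f_2(t)=t^{\bar p}-b^{\bar p-1}t$, and set
$$
f_\tau(t)=\operatorname{sign}(t-b)\,|f_1(t)|^{2-\tau}|f_2(t)|^{\tau-1}\qquad\text{for }\tau\in[1,2].
$$
The function $g$ associated to $f_\tau$ is a convex combination of those associated to $f_1$ and $f_2$. Hence \eqref{F2} and \eqref{F3} hold. The regularity of $f_\tau$ at $b$ follows from $f_\tau'=g_\tau f_\tau/t$, since $f_i/(t-b)$ and $(t-b)g_i$ are Lipschitz near $b$ for $i=1,2$.

Thus every $f_\tau$ satisfies the hypotheses of the proposition, and $f_\tau(t)$ and $f_\tau'(t)$ are continuous in $[0,2]\times[0,\infty)$. Moreover, $f_\tau(t)/t^{p_\tau}$ converges as $t\to\infty$, uniformly in $\tau$, to a positive continuous function of $\tau$. Here $p_\tau\in[1,p_*)$ is continuous in $\tau$. We set $f_\tau(t)=f_\tau'(0)t$ for $t<0$.

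Let $X$ be the space of continuous radial functions vanishing at infinity. Let $\mathcal S\subset[0,2]\times X$ be the set of pairs $(\tau,u)$ such that $u$ is a ground state for $f_\tau$ of Morse index one.

\emph{Step 2: $\mathcal S$ is bounded.} Suppose that $(\tau_j,u_j)\in\mathcal S$, $\tau_j\to\tau$, and $M_j=u_j(0)\to\infty$. Let $\rho_j^{2s}=M_j/f_{\tau_j}(M_j)$. A subsequence of $u_j(\rho_jx)/M_j$ converges locally uniformly to a radially nonincreasing function $v$ with
$$
Av=v^{p_\tau},\qquad0\leq v\leq v(0)=1.
$$
Since $v=G_1*(v+v^{p_\tau})$, we have $v>0$. Testing with the first Dirichlet eigenfunction of $A$ in $B_r$, we find $v(r)^{p_\tau-1}\leq Cr^{-2s}$. Hence $p_\tau>1$, and $v$ vanishes at infinity.

If $n>2s$, the Riesz decomposition \cite{La} shows that $v$ is the Riesz potential of $v^{p_\tau}$. This contradicts Theorem \ref{quoted}(iii). If $n\leq2s$, testing with a cut-off function at scale $r$ gives
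$$
\int_{B_r}v^{p_\tau}\leq Cr^{n-2s}\int_{\R^n}\frac{v(rx)}{(1+|x|)^{n+2s}}\,dx\to0\qquad\text{as }r\to\infty,
$$
which is again a contradiction.

\emph{Step 3: $\mathcal S$ is compact.} Let $(\tau_j,u_j)\in\mathcal S$. Along a subsequence, $\tau_j\to\tau$ and $u_j\to u$ locally uniformly. The function $u$ is radially nonincreasing, $u(0)\geq b$, and $Au=f_\tau(u)$. Translating to infinity, we see that $u(\infty)$ is a zero of $f_\tau$.

Suppose that $u(\infty)=b$. Then $f_\tau'(u)\geq f_\tau'(b)/2>0$ outside a ball. Take a two-dimensional space of radial test functions supported in an annulus, and dilate it by a large factor. On the resulting space $A-f_\tau'(u)$ is negative definite. So is $A-f_{\tau_j}'(u_j)$ for $j$ large, a contradiction.

Hence $u(\infty)=0$, and by monotonicity $u_j\to u$ in $X$. We note that every nontrivial solution $u\in X$ of $Au=f_\tau(u)$ is positive. Indeed, $u=G_\Lambda*(f_\tau(u)+\Lambda u)$, and for $\Lambda$ large $f_\tau(t)+\Lambda t$ is increasing on the range of $u$. A negative minimum $m$ would satisfy $m\geq m+f_\tau(m)/\Lambda>m$. So $u\geq0$, and then $u>0$. Thus our limit is a ground state. Its Morse index is at most one, by the uniform convergence of the potentials, and so it equals one by Lemma \ref{lin}.

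\emph{Step 4: counting.} Consider the map
$$
\Psi(\tau,u)=u-(A+1)^{-1}\{f_\tau(u)+u\}
$$
from $[0,2]\times X$ to $X$. Both $\Psi$ and $\partial_u\Psi$ are continuous. At a point of $\mathcal S$, with $\lambda=-f_\tau'(0)$, we have
$$
\partial_u\Psi=(A+1)^{-1}(A+\lambda)\,\big\{\mathrm{Id}-(A+\lambda)^{-1}(f_\tau'(u)+\lambda)\big\}.
$$
The first factor is an isomorphism of $X$. The second one is a compact perturbation of the identity. It is injective, by Lemma \ref{integr} and Propositions \ref{index} and \ref{oned}. By the implicit function theorem, near this point the zeros of $\Psi$ form a continuous graph over $\tau$.

These zeros are positive, as seen in Step 3. They have Morse index one, because $0$ is not in the radial spectrum of $L$ at the given point, and because of Lemma \ref{lin}(ii). Since $\mathcal S$ is compact, the number of its points over $\tau$ is finite and independent of $\tau$. It is at least two for $\tau=0$, and it equals one for $\tau=2$ by Theorem \ref{FLS}(ii). This contradiction ends the proof.
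\end{proof}

\section{Proof of Theorems \ref{main}, \ref{bistable}, and \ref{osc}}

\begin{proof}[Proof of Theorem \ref{osc}]
We have $A-V=H-\omega$. Hence $0$ is its second radial eigenvalue exactly when $\mu_2=1$. The result is then Proposition \ref{ordered}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{quoted}(i), every ground state is a translate of a radial one. It is nondegenerate and has Morse index one, by Proposition \ref{index}. Uniqueness now follows from Proposition \ref{unique}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bistable}]
Combine Theorem \ref{quoted}(i) with Propositions \ref{oned} and \ref{unique}.
\end{proof}

\end{document}
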